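\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\par\noindent\textbf{Proof}\hspace{1em}}{\hfill$\Box$\par\medskip}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{Imbrex Pencils and the Secant Defect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We turn the imbrex axiom for parapolar spaces into a numerical invariant of complex projective manifolds with local quadratic entry locus. With it we prove that the secant defect of such a manifold is at most $8$, unless the manifold is a quadric. More precisely, a defect of at least $5$ occurs only in the dimensions realized by linear sections of the spinor tenfold and of the exceptional variety $\cE_{6,1}$. The main step is a complete classification of the manifolds with quadratic entry locus and defect at least $3$ whose secant variety fills the ambient space.
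\end{abstract}

\section{Introduction}

Zak \cite{Zak} showed that there are exactly four Severi varieties. Their secant defects are $1$, $2$, $4$ and $8$, and it is a long-standing question whether a smooth variety whose secant variety is not the whole space can have secant defect greater than $8$, see \cite{LV}. In a Severi variety two general points lie on a quadric whose dimension is the secant defect $\delta$. Russo \cite{Russo} studied all manifolds with this property under the name \emph{LQEL manifolds}, for ``local quadratic entry locus''. Ionescu and Russo expect those with $\delta\geq3$ to come from homogeneous varieties by linear section and isomorphic projection, see \cite{IRdef,RussoBook}. This predicts that $\delta\leq 8$ for every LQEL manifold other than a quadric.

The strongest results in this direction that we know of depend on the dimension $n$. Russo \cite{Russo} proved that $2^{\lfloor(\delta-1)/2\rfloor}$ divides $n-\delta$, and classified the case $\delta\geq n/2$. Fu \cite{Fu} obtained further restrictions, with an upper bound on $\delta$ that is logarithmic in $n$. Nash \cite{Nash} explained the divisibility by means of $K$-theory. These results leave infinitely many possible dimensions for every value of $\delta$. In the present paper we prove the bound $\delta\leq 8$, and we show that for $\delta\geq5$ the pair $(n,\delta)$ is one of
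\[(9,5),\quad(10,6),\quad(13,5),\quad(14,6),\quad(15,7),\quad(16,8).\]
All six pairs occur.

Our starting point lies in incidence geometry. An LQEL manifold looks like a strong parapolar space of diameter 2, with the quadric $\xi(x,y)$ through two points in the role of their symplecton. Schillewaert and Van Maldeghem \cite{SVM} characterized the Segre varieties, the line Grassmannians, the spinor tenfold and $\cE_{6,1}$ among such geometries through the following axiom.

\begin{itemize}
\item[(Imb)] \em If no point of a line $L$ is collinear with the point $x$, then any two of the symplecta $\xi(x,y)$, $y\in L$, share a maximal singular subspace.
\end{itemize}

We borrow two things from them: the family of symplecta joining a point to a line, and the principle that a condition on this family should be inherited by point residues. Their classification does not apply to LQEL manifolds, since the quadrics of the family may degenerate. Indeed, (Imb) already fails for hyperplane sections of the homogeneous examples. But the family is a quadric bundle over $\PP^1$, so it has a degree $e$. The integer $2e-\delta$ counts its singular members, and (Imb) holds when this integer is zero.

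It turns out that the residual nature of (Imb) survives in this numerical form. The residue of a point is the variety of lines through it. Russo showed that it is a manifold of the same kind, with $\delta$ lowered by $2$ and $n-\delta$ halved, and with a secant variety that fills the ambient space. For such filling manifolds of Picard number one we find $e=\frac12(n-\delta)+1$. If the residue again has Picard number one, then passing to it preserves $2e-\delta$, that is, it lowers $e$ by exactly $1$. Hence
\[\tfrac12(n-\delta)+1=\tfrac14(n-\delta)+2,\]
and so $n-\delta=4$.

Section~\ref{pre} collects the known results that we use. In Section~\ref{deg} we show that the pairs of points with tangent spaces in special position can be avoided by a curve. Section~\ref{pencils} introduces the pencils and compares them with their residues. The classification and the bound follow in Section~\ref{class}.

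\section{Preliminaries}\label{pre}

We work over $\mathbb{C}$. A \emph{manifold} is a smooth irreducible projective variety $X\subset\PP(V)$ spanning the space $\PP(V)$ of $1$-dimensional subspaces of $V$. We write $n$ for its dimension and $H$ for the hyperplane class. When no confusion arises, we use the same letter for a point and for a vector spanning it. Two distinct points are \emph{collinear} if the line joining them lies in $X$.

The affine tangent spaces $\hT_xX\subset V$ form a vector bundle $\hT X$ of rank $n+1$. If $f:\PP^1\to X$ has degree $d=H\cdot f$, then the Euler sequence gives
\begin{equation}\label{euler}
\deg f^*\hT X=-K_X\cdot f-(n+1)d.
\end{equation}
The morphism $f$ is \emph{free} if $f^*T_X$ is globally generated. On any smooth variety, a general deformation of a free rational curve passes through a general point and avoids any given closed subset of codimension at least $2$, see \cite[II.3]{Kollar}.

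\subsection{Manifolds with quadratic entry locus}

Let $SX$ be the secant variety of $X$ and let $\delta=2n+1-\dim SX$ be the \emph{secant defect}. For general $p\in SX$, the \emph{entry locus} $\Sigma_p$ is the closure of the set of points $x\in X$ such that $p\in\<x,y\>$ for some $y\in X\setminus\{x\}$. It has pure dimension $\delta$. By a quadric of dimension $\delta$ we mean a quadric hypersurface of a $(\delta+1)$-space.

Following \cite{Russo}, we say that $X$ is an \emph{LQEL manifold of type $\delta$} if, for general $x,y\in X$ and general $p\in\<x,y\>$, the components of $\Sigma_p$ through $x$ and $y$ form a quadric of dimension $\delta$. If this quadric is all of $\Sigma_p$, then $X$ is a \emph{QEL manifold}. For $\delta\geq1$ the quadric is smooth and depends only on $x$ and $y$, and we denote it by $\xi(x,y)$. The case $\delta=n$ is that of a quadric. We call $X$ \emph{proper} if $1\leq\delta<n$.

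For a general point $w\in X$, let $Y_w\subset\PP(T_wX)$ be the variety of lines of $X$ through $w$. We call it the \emph{residue} of $w$.

\begin{theorem}[Russo {\cite[Theorems 2.1 and 2.3]{Russo}}]\label{russo}
Let $X$ be a proper LQEL manifold of type $\delta$.
\begin{itemize}
\item[$(i)$] The manifold $X$ is rationally connected. For general $x,y$, a general conic $C$ of $\xi(x,y)$ through $x$ and $y$ is free, and $-K_X\cdot C=n+\delta$.
\item[$(ii)$] If $\delta\geq3$, then $\Pic X=\Z H$ and $-K_X=\frac{n+\delta}{2}H$. For general $w$, the residue $Y_w$ is a QEL manifold of type $\delta-2$ and dimension $\frac{n+\delta}{2}-2$, and $SY_w=\PP(T_wX)$.
\end{itemize}
\end{theorem}

\begin{theorem}[Ionescu \& Russo {\cite[Theorem 2.2]{IRcc}}]\label{cc}
Let $X$ be a linearly normal manifold in which two general points lie on an irreducible conic. Then either $\Pic X=\Z H$, or $X$ is one of the following.
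\begin{itemize}
\item[$(a)$] The quadratic Veronese embedding of $\PP^n$.
\item[$(b)$] The blow-up of $\PP^n$ along a linear $\PP^s$, $0\leq s\leq n-2$, embedded by the quadrics through $\PP^s$.
\item[$(c)$] A hyperplane section of the Segre variety $\PP^a\times\PP^b$, with $a,b\geq2$ and $a+b=n+1$.
\item[$(d)$] The Segre variety $\PP^a\times\PP^b$, with $a+b=n$.
\end{itemize}
\end{theorem}

\subsection{Lines}\label{lines}

For a line $M\subset X$ put
\[K_M=\bigcap_{z\in M}\hT_zX=H^0(M,\hT X|_M).\]
We recall some standard facts, see \cite[\S1]{Hwang}. There is a dense open set $X^\circ\subset X$ such that every line meeting $X^\circ$ is free. A free line $M$ has normal bundle $N=\cO(1)^m\oplus\cO^{n-1-m}$, and $K_M$ has dimension $m+2$. The family of lines is smooth at $M$, and the family of pointed lines is smooth over $X$ along $M$.

Identify $T_wX$ with $\hT_wX/\<w\>$. If $w\in M\cap X^\circ$ and $u\in Y_w$ is the point given by $M$, then
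\begin{equation}\label{vmrt}
\hT_uY_w=K_M/\<w\>.
\end{equation}
For any other point $x$ of $M$, evaluation at $w$ maps the sections of $N$ that vanish at $x$ isomorphically onto the image of $K_M/\<w\>$ in the fibre $N_w$.

\subsection{Filling manifolds}\label{fill}

We call $X$ \emph{filling} if it is a proper QEL manifold with $SX=\PP(V)$. Then $\dim V=2n+2-\delta$, and $X$ has codimension $n+1-\delta\geq2$. By Theorem~\ref{russo}, the general residue of a proper LQEL manifold of type at least $3$ is filling.

Let $B$ be the blow-up of $X\times X$ along the diagonal, with exceptional divisor $\Delta$. The secant and tangent lines of $X$ form a subbundle $\cK\subset V\otimes\cO_B$ of rank $2$. Put $S=\PP(\cK)$ and let $\sigma:S\to\PP(V)$ be the natural morphism, whose image is $SX$. The next lemma is known, see \cite{IR2}, and we include the short proof.

\begin{lemma}\label{basic}
Let $X$ be filling.
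\begin{itemize}
\item[$(i)$] For general $x,y$ we have $X\cap\<\xi(x,y)\>=\xi(x,y)$ as sets.
\item[$(ii)$] The general fibre of $\sigma$ is irreducible.
\item[$(iii)$] The manifold $X$ is linearly normal.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p$ be general and put $\xi=\Sigma_p$, so that $p\in\<\xi\>\setminus X$. If $z\in X\cap\<\xi\>$ were not on $\xi$, then the line $\<z,p\>$ would meet $\xi$ in a point other than $z$. This gives $z\in\Sigma_p=\xi$, a contradiction. Hence $(i)$ holds.

The fibre $\sigma^{-1}(p)$ has pure dimension $\delta$, and its part over $\Delta$ has smaller dimension. The remaining part consists of the ordered pairs of distinct points of $\xi$ on a line through $p$. It is isomorphic to an open subset of $\xi$, whence $(ii)$.

Suppose that $X$ is the isomorphic projection of a manifold $X'$ from a point. Then $SX'$ is a hypersurface not containing that point, and it has degree at least $2$ because $X'$ spans its ambient space. So $\sigma$ factors through a finite morphism $SX'\to\PP(V)$ of degree at least $2$, which contradicts $(ii)$.
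\end{proof}

\section{Degenerate pairs of points}\label{deg}

In this section $X$ is a filling manifold. For $x,y\in X$ we put
\[F(x,y)=\hT_xX\cap\hT_yX.\]
This space has dimension at least $\delta$, with equality if and only if $\hT_xX+\hT_yX=V$. If equality fails, then we call the pair $(x,y)$ \emph{degenerate}. The degenerate pairs form a closed subset $R_X$ of $X\times X$, which is not all of $X\times X$ by Terracini's lemma.

For a general pair, the subspace $\{x,y\}^\perp$ defined by the quadric $\xi(x,y)$ has dimension $\delta$ and lies in $F(x,y)$. Therefore
\begin{equation}\label{perp}
F(x,y)=\{x,y\}^\perp\quad\text{and}\quad\<\xi(x,y)\>=\PP\bigl(\<x,y\>\oplus F(x,y)\bigr).
\end{equation}

The divisor computation below is in the spirit of those made by Ein and Shepherd-Barron \cite{ESB} for special Cremona transformations.

\begin{lemma}\label{codim2}
If $\Pic X=\Z H$, then $R_X$ has codimension at least $2$ in $X\times X$.
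\end{lemma}

\begin{proof}
We use the notation of Subsection~\ref{fill}. Let $H_1,H_2$ be the pullbacks of $H$ from the two factors, and put $h=\sigma^*\cO(1)$. We use the same symbol for a divisor class on $B$ and for its pullback to $S$.

The bundle $\cK$ contains the line subbundles $\cO(-H_1)$ and $\cO(-H_2)$, and $\det\cK=\cO(\Delta-H_1-H_2)$. Let $S_i\subset S$ be the section defined by $\cO(-H_i)$. It is the zero divisor of the map $\cO(-h)\to\cK/\cO(-H_i)$. Hence
\begin{equation}\label{sections}
S_1\sim h+\Delta-H_2,\qquad S_2\sim h+\Delta-H_1.
\end{equation}
Note that $\sigma(S_1)=\sigma(S_2)=X$.

Suppose that $R_X$ contains a prime divisor. Let $D\subset S$ be the preimage of its strict transform in $B$, which is again a prime divisor. As $X$ is rationally connected, $\Pic(X\times X)=\Z H_1\oplus\Z H_2$. So
\[D\sim\alpha H_1+\beta H_2-\gamma\Delta\quad\text{with }\alpha,\beta\geq0.\]
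Consider a point of $S$ outside $S_1\cup S_2$ that lies over a pair $(x,y)$ with $x\neq y$. There the image of $d\sigma$ is given by $\hT_xX+\hT_yX$. Hence $\sigma$ is not smooth at any point of $D$.

By generic smoothness, a general fibre of $\sigma$ misses $D$. It also misses $S_1$ and $S_2$. Since $\delta\geq1$, it contains a complete curve $C$ with $H_1\cdot C>0$. From (\ref{sections}) we get $H_1\cdot C=H_2\cdot C=\Delta\cdot C$, and then $D\cdot C=0$ yields $\gamma=\alpha+\beta$. Using (\ref{sections}) again, we find
\[D+\alpha S_2+\beta S_1\sim(\alpha+\beta)h.\]

By Lemma~\ref{basic}$(ii)$ we have $\sigma_*\cO_S=\cO_{\PP(V)}$. So there is an effective divisor $Z\neq0$ on $\PP(V)$ with
\[\sigma^*Z=D+\alpha S_2+\beta S_1.\]
Since $\sigma$ is surjective, every component of $Z$ is the image of a component of $\sigma^*Z$. That component must be $D$, because $X$ has codimension at least $2$. As $D$ appears with multiplicity one, $Z$ is reduced and equal to $\sigma(D)$.

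At a general point of $D$ the morphism $D\to Z$ is smooth, $Z$ is smooth at the image point, and a local equation of $Z$ pulls back to a local equation of $D$. Hence $d\sigma$ is surjective at that point, a contradiction.
\end{proof}

The assumption on the Picard group is needed. In $\PP^1\times\PP^2$, any two points in the same plane form a degenerate pair. The next lemma describes all filling manifolds that violate the assumption.

\begin{lemma}\label{scroll}
Suppose that $\Pic X\neq\Z H$. Then, for general $x\in X$, there is a free line $L\subset X$ with $-K_X\cdot L=n$ such that $(x,y)\notin R_X$ for all $y\in L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{basic}$(iii)$ we may apply Theorem~\ref{cc}. We have $n\geq2$ and $\dim\PP(V)\leq2n$. This excludes $(a)$ and $(c)$, and forces $s=n-2$ in $(b)$. In $(d)$ it leaves $\PP^1\times\PP^{n-1}$ and $\PP^2\times\PP^2$, and the secant variety of the latter is a cubic hypersurface. So $X$ is the rational normal scroll of a bundle $\cE$ on $\PP^1$, with $V^*=H^0(\cE)$ and
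\[\cE=\cO(1)^n\quad\text{or}\quad\cE=\cO(1)^{n-1}\oplus\cO(2).\]

Let $\Lambda_x$ be the fibre through $x$, let $\Lambda$ be another fibre, and let $L$ be a line in $\Lambda$. Then $L$ is free and $-K_X\cdot L=n$. If $(x,y)$ is degenerate for some $y\in L$, then some hyperplane section of $X$ contains $\Lambda_x$ and $\Lambda$ and is singular at $x$. Such a section comes from $H^0(\cE(-2))$. This space is zero in the first case. In the second case it is $1$-dimensional, and the section equals $\Lambda_x+\Lambda+X_0$ for a fixed subscroll $X_0$. For $x\notin X_0$, this divisor is smooth at $x$.
\end{proof}

\section{Imbrex pencils}\label{pencils}

In this section $X$ is a filling manifold of type $\delta\geq3$. By Theorem~\ref{russo}$(ii)$, Lemma~\ref{codim2} applies to $X$.

\begin{lemma}\label{collinear}
If $x$ and $y$ are equal or collinear, then $(x,y)$ is degenerate.
\end{lemma}

\begin{proof}
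This is clear if $x=y$. Let $M$ be any line of $X$. By (\ref{euler}), the bundle $\hT X|_M$ of rank $n+1$ has degree $\frac{n+\delta}{2}-(n+1)$. As a subbundle of a trivial bundle it has no positive summand. So it has at least $\frac{n+\delta}{2}$ trivial summands, and $\dim K_M\geq\frac{n+\delta}{2}>\delta$.
\end{proof}

Let $x\in X$ and let $f:\PP^1\to X$ be a morphism of degree $d>0$. We call $(x,f)$ \emph{admissible} if no pair $(x,f(t))$ is degenerate, and if (\ref{perp}) and Lemma~\ref{basic}$(i)$ hold for $(x,f(t))$ for all but finitely many $t$. In that case the spaces $F(x,f(t))$ form a subbundle $F$ of $V\otimes\cO$, and there is an exact sequence
\[0\to F\to(\hT_xX\otimes\cO)\oplus f^*\hT X\to V\otimes\cO\to0.\]
By (\ref{euler}) and Theorem~\ref{russo}$(ii)$,
\begin{equation}\label{degF}
\deg F=-\Bigl(\frac{n-\delta}{2}+1\Bigr)d.
\end{equation}

\begin{lemma}\label{pencil}
Let $(x,f)$ be admissible. Then there are a subbundle $\cV\subset V\otimes\cO$ of rank $\delta+2$ and a symmetric bilinear form $b$ on $\cV$ with values in $\cO(-d)$ such that the following hold for every $t\in\PP^1$.
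\begin{itemize}
\item[$(i)$] The form $b_t$ is nonzero. The quadric $\xi_t\subset\PP(\cV_t)$ that it defines is a subscheme of $X$ containing $x$ and $f(t)$.
\item[$(ii)$] We have $F_t=\{x,f(t)\}^\perp$ with respect to $b_t$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{perp}) and Lemma~\ref{basic}$(i)$, the quadric $\xi(x,f(t))$ depends rationally on $t$. The quadrics of dimension $\delta$ in $\PP(V)$, each taken with its ambient $(\delta+1)$-space, form a projective variety. So the family extends over $\PP^1$. This gives $\cV$ and a nowhere vanishing form $b$ with values in some line bundle $A$. The extended family is flat over $\PP^1$ and its general member lies in $X$. Hence all its members are subschemes of $X$, and they all contain $x$ and $f(t)$.

The points $f(t)$ define a subbundle $f^*\cO(-1)\cong\cO(-d)$ of $\cV$, and $b(x,\cdot)$ maps it to $A$. If this map vanished at $t$, then $f(t)$ would equal $x$, or the line $\<x,f(t)\>$ would lie in $\xi_t\subset X$. Both are impossible by Lemma~\ref{collinear}. So $A\cong\cO(-d)$, and $x$ and $f(t)$ span a hyperbolic plane in every fibre of $\cV$. The orthogonal complements of these planes form a subbundle of rank $\delta$. By (\ref{perp}) it agrees with the subbundle $F$ at a general point, and hence everywhere.
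\end{proof}

We call $(\xi_t)$ the \emph{imbrex pencil} of $(x,f)$. To explain the name, let $f$ be a line and put $e=-\deg F$. The discriminant of $b|_F$ has degree $2e-\delta$, and its zeros are the singular members of the pencil. If there are none, then $F\cong F^*(-1)$. Since $F$ has no positive summand, this forces $F\cong\cO^{\delta/2}\oplus\cO(-1)^{\delta/2}$. The space $H^0(F)\subset V$ is totally isotropic for every $b_t$, as $H^0(\cO(-1))=0$. Together with $x$ it spans a maximal linear subspace of every $\xi_t$, and this is the conclusion of (Imb).

Our next aim is to place a pencil inside the residue of a point. Put $m=\frac{n+\delta}{2}-2$. We shrink $X^\circ$ so that $Y_w$ is a filling manifold of dimension $m$ and type $\delta-2$ for every $w\in X^\circ$. Define
\[\cC=\{(w,x): w\in X^\circ,\ x\text{ is collinear with }w\},\qquad\cW=\cC\times_{X^\circ}\cC.\]
By Subsection~\ref{lines}, both varieties are smooth and irreducible, and
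\[\dim\cW=n+2(m+1)=2n+\delta-2.\]
We write the points of $\cW$ as triples $(w,x,y)$. Let $\cW^\circ$ be the dense open set of triples for which the lines $wx$ and $wy$ form a nondegenerate pair of points of $Y_w$.

\begin{lemma}\label{smooth}
The morphism $\cW^\circ\to X\times X$, $(w,x,y)\mapsto(x,y)$, is smooth.
\end{lemma}

\begin{proof}
Put $M=wx$ and $M'=wy$. A tangent vector to $\cC$ at $(w,x)$ that leaves $x$ fixed consists of a section of the normal bundle of $M$ vanishing at $x$, together with a compatible displacement of $w$. By Subsection~\ref{lines}, it is determined by that displacement, which is an arbitrary element of $K_M/\<w\>$. So the kernel of the differential of our morphism is isomorphic to $(K_M\cap K_{M'})/\<w\>$. By (\ref{vmrt}) and the definition of $\cW^\circ$, this space has dimension $\delta-2$. That is $\dim\cW-\dim(X\times X)$, so the differential is surjective.
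\end{proof}

The following theorem is the numerical form of the residual property of (Imb).

\begin{theorem}\label{residue}
Let $w\in X$ be general, put $Y=Y_w$, and let $u\in Y$ be general. Let $g:\PP^1\to Y$ be a free morphism of degree $d>0$ such that $(u,g(t))\notin R_Y$ for all $t$. Then
\[-K_Y\cdot g=(\delta-1)d.\]
\end{theorem}

\begin{proof}
Let $M$ be the line of $X$ given by $u$, and let $x$ be a general point of $M$. Then $(w,x)$ is a general point of $\cC$. Let $\Gamma$ be the fibre of $\cW^\circ$ over $(w,x)$. It is the part of the cone over $Y$, with its vertex $w$ removed, that lies over $\{u'\in Y:(u,u')\notin R_Y\}$.

By Lemmas~\ref{codim2} and~\ref{smooth}, the preimage of $R_X$ has codimension at least $2$ in $\cW^\circ$. Since $(w,x)$ is general, the set $\{y\in\Gamma:(x,y)\in R_X\}$ has codimension at least $2$ in $\Gamma$. Lemma~\ref{smooth} also shows that (\ref{perp}) and Lemma~\ref{basic}$(i)$ hold for $(x,y)$ when $y$ is general in $\Gamma$.

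The cone minus its vertex is the total space of $\cO_Y(1)$. So the zero section lifts $g$ to a free rational curve in $\Gamma$. Let $f:\PP^1\to\Gamma$ be a general deformation of this curve. By the previous paragraph, $(x,f)$ is admissible. We replace $g$ by the projection of $f$ to $Y$. This changes neither $d$ nor $K_Y\cdot g$, and $f$ has degree $d$ as well.

Let $M_t$ be the line joining $w$ and $f(t)$, and put $G_t=K_M\cap K_{M_t}$. Then $w\in G_t\subset F_t$, and (\ref{vmrt}) gives
\[G_t/\<w\>=\hT_uY\cap\hT_{g(t)}Y.\]
No pair $(u,g(t))$ is degenerate, so the spaces $G_t$ form a subbundle $G\subset F$ of rank $\delta-1$. Its quotient by the trivial subbundle spanned by $w$ is the kernel of the surjection $(\hT_uY\otimes\cO)\oplus g^*\hT Y\to T_wX\otimes\cO$. Hence (\ref{euler}) yields
\begin{equation}\label{degG}
\deg G=-K_Y\cdot g-(m+1)d.
\end{equation}

Now let $b$ and $\xi_t$ be as in Lemma~\ref{pencil}. The constant vector $w$ is a section of $F$. So $b(w,w)$ is a section of $\cO(-d)$, and it is therefore zero. As $w$ is orthogonal to $x$ and to $f(t)$, both $M$ and $M_t$ lie on $\xi_t$, for every $t$.

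We claim that $b(w,\cdot):F\to\cO(-d)$ is surjective with kernel $G$. Let $v\in F_t$ with $b_t(w,v)=0$. Then $v$ is orthogonal to $w$, $x$ and $f(t)$, and hence to every point $z$ of $M\cup M_t$. So $v$ lies in the affine Zariski tangent space of $\xi_t$ at $z$. Since $\xi_t$ is a subscheme of $X$, it follows that $v\in\hT_zX$ for all such $z$, that is, $v\in G_t$. Thus the kernel of $b_t(w,\cdot)$ on $F_t$ is contained in the hyperplane $G_t$ of $F_t$. It must then equal $G_t$, which proves the claim.

Consequently $\deg F=\deg G-d$. Substituting (\ref{degF}) and (\ref{degG}), we obtain
\[-K_Y\cdot g=\Bigl(m+1-\frac{n-\delta}{2}\Bigr)d=(\delta-1)d.\]
\end{proof}

\section{Manifolds of large secant defect}\label{class}

\subsection{Examples}

Let $\mathbb{G}(1,4)\subset\PP^9$ be the Grassmannian of lines of $\PP^4$, let $\mathbb{S}_{10}\subset\PP^{15}$ be the spinor tenfold, and let $\cE_{6,1}\subset\PP^{26}$ be the $16$-dimensional Severi variety. They are QEL manifolds with $(n,\delta)$ equal to $(6,4)$, $(10,6)$ and $(16,8)$, respectively, and each is the residue of the next. The first two are filling. A general hyperplane section of a QEL manifold of positive type is again a QEL manifold, with $n$ and $\delta$ both lowered by one, see \cite{Russo}. So all values of $n$ and $\delta$ in the next two theorems occur.

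\subsection{Classification of filling manifolds}

We use two classical results on a manifold $X$ with $\Pic X=\Z H$. If $-K_X=(n-1)H$ and $h^0(H)=n+4$, then $X$ is a del Pezzo manifold of degree $5$, and its linearly normal model is a linear section of $\mathbb{G}(1,4)$ \cite{Fujita}. If $-K_X=(n-2)H$ and $h^0(H)=n+6$, then $X$ is a Mukai manifold of genus $7$, and its linearly normal model is a linear section of $\mathbb{S}_{10}$ \cite{Mukai}.

\begin{theorem}\label{filling}
A QEL manifold $X$ of type $\delta\geq3$ with $SX=\PP(V)$ that is not a quadric is projectively equivalent to one of the following.
\begin{itemize}
\item[$n=\delta+2$:] $\mathbb{G}(1,4)$ or a smooth hyperplane section of it.
\item[$n=\delta+4$:] $\mathbb{S}_{10}$ or a smooth linear section of it of codimension at most $3$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $Y$ be a general residue and let $u\in Y$ be general. Then $Y$ is filling, of dimension $m=\frac{n+\delta}{2}-2$ and type $\delta-2\geq1$.

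Suppose first that $\Pic Y$ is generated by the hyperplane class. By Lemma~\ref{codim2}, the points $u'$ with $(u,u')\in R_Y$ form a set of codimension at least $2$ in $Y$. By Theorem~\ref{russo}$(i)$, there is a free conic in $Y$ of anticanonical degree $m+\delta-2$, and a general deformation of it avoids that set. Theorem~\ref{residue} gives $m+\delta-2=2(\delta-1)$. Hence $m=\delta$ and $n=\delta+4$.

Otherwise we apply Theorem~\ref{residue} to the line of $Y$ provided by Lemma~\ref{scroll}. This gives $m=\delta-1$, and so $n=\delta+2$.

By Lemma~\ref{basic}$(iii)$ we have $h^0(H)=\dim V=2n+2-\delta$. If $n=\delta+2$, then $-K_X=(n-1)H$ and $h^0(H)=n+4$. If $n=\delta+4$, then $-K_X=(n-2)H$ and $h^0(H)=n+6$. The results quoted above identify $X$, and the inequality $\delta\geq3$ bounds the codimension of the section.
\end{proof}

\subsection{The bound on the secant defect}

\begin{theorem}\label{main}
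An LQEL manifold $X$ that is not a quadric has secant defect $\delta\leq8$. If $\delta\geq5$, then one of the following holds.
\begin{itemize}
\item[$(i)$] $\delta\in\{5,6\}$, $n=\delta+4$, and $X$ is $\mathbb{S}_{10}$ or a smooth hyperplane section of it.
\item[$(ii)$] $\delta\in\{5,6,7,8\}$, $n=\delta+8$, and the general residue of $X$ is a smooth linear section of $\mathbb{S}_{10}$ of codimension $8-\delta$.
\end{itemize}
If $\delta=8$, then $X$ is $\cE_{6,1}$ or an isomorphic projection of it.
\end{theorem}

\begin{proof}
Assume that $\delta\geq5$. By Theorem~\ref{russo}$(ii)$, a general residue $Y\subset\PP^{n-1}$ is filling of type $\delta-2\geq3$. So it is listed in Theorem~\ref{filling}.

If $Y$ is a section of $\mathbb{G}(1,4)\subset\PP^9$ of codimension $c\leq1$, then $(n,\delta)=(10-c,6-c)$. If $Y$ is a section of $\mathbb{S}_{10}\subset\PP^{15}$ of codimension $c\leq3$, then $(n,\delta)=(16-c,8-c)$. In particular $\delta\leq8$.

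Finally, Russo's classification for $\delta\geq n/2$ \cite[Corollaries 3.1 and 3.2]{Russo} states that an LQEL manifold with $(n,\delta)=(10,6)$, $(9,5)$ or $(16,8)$ is, respectively, $\mathbb{S}_{10}$, a hyperplane section of $\mathbb{S}_{10}$, or $\cE_{6,1}$ up to isomorphic projection.
\end{proof}

\subsection{What remains open}

For $(n,\delta)=(13,5)$, $(14,6)$ and $(15,7)$ we have identified the residue of $X$, but we have not shown that $X$ itself comes from a linear section of $\cE_{6,1}$. By Theorem~\ref{main}, these three cases are all that is left of the expected classification for $\delta\geq5$. For $\delta=3$ and $\delta=4$ the dimension is unbounded, as the line Grassmannians and their hyperplane sections show, and our results cover only the filling manifolds. Our argument also depends on the entry loci being quadrics, so it does not decide whether the bound $\delta\leq8$ holds for every manifold with $SX\neq\PP(V)$.

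\end{document}
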